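\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{definition}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newcommand{\para}{\par\medskip\refstepcounter{subsection}\noindent{\bf\thesubsection}\ \ }
\numberwithin{equation}{subsection}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\tG}{\widetilde\Gamma}

\begin{document}

\title{Note on zero-cycles supported on curves\\ in a very general abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\para
Let $A$ be a complex abelian variety of dimension $g$. The \emph{orbit} of a point $z=(z_1,\ldots,z_k)\in A^k$ is
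$$
|z|:=\Big\{z'\in A^k:\ \sum [z'_j]=\sum [z_j]\ \text{ in } CH_0(A)\Big\}.
$$
It is a countable union of closed subvarieties. We write $\dim_z|z|$ for the largest dimension of an irreducible subvariety of $|z|$ through $z$.

If the $z_j$ are very general points of subvarieties of dimension at least two, Mumford's argument \cite{Mu} gives $\dim_z|z|=0$ for every $k$. For points on a curve this fails when $k$ is large, because of linear equivalence. The problem considered here is how large $k$ has to be. We show that on a very general abelian variety it is exponential in $g$, whatever the curve.

\para
Let $f:C\to A$ be a non-constant map from a smooth connected projective curve. Let $P_f$ be the largest abelian subvariety of $J(C)$ in the kernel of $f_*:J(C)\to CH_0(A)$. The number
$$
h(f):=\dim J(C)/P_f
$$
is the dimension of the part of $CH_0(A)$ supported on the curve. We put
$$
N:=\frac{g(g+1)}2,\qquad h_g:=\left\lceil \frac{2^{(g-9)/128}-1}{N}\right\rceil .
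$$

\begin{Theorem}\label{thm}
Let $A$ be a very general polarized abelian variety of dimension $g$, of any polarization type.
\begin{enumerate}
\item For every non-constant $f:C\to A$ we have
$$h(f)\geq h_g.$$
\item If an irreducible subvariety $Z\subset C^k$ is mapped by $f^k$ into an orbit, then
$$\dim Z\leq \max(k/2,\ k-h_g).$$
\item If $C_1,\ldots,C_k\subset A$ are irreducible curves and $z\in C_1\times\cdots\times C_k$ is very general, then its orbit in $A^k$ satisfies
$$\dim_z|z|\leq\max(0,\ k-h_g).$$
\end{enumerate}
\end{Theorem}

(Part 3 is proved in \ref{third}, and parts 1 and 2 are deduced from it in \ref{first}.)

\para
Voisin \cite{V1} proved that orbits in $A^k$ have dimension at most $k-1$ for every $A$. For very general $A$ they are countable if $g$ is large in terms of $k$. This is due to Pirola \cite{P1} for $k=2$, to Alzati and Pirola \cite{AP} for $k=3$, and to Voisin \cite{V1} in general. Martin \cite{Ma} showed that $g\geq 2k-2$ suffices when $k\geq4$. These results lead to bounds linear in $g$ in place of $h_g$.

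Pirola \cite{P2} proved that a curve in a very general $A$ has geometric genus greater than $g(g-1)/2$ for $g\geq 4$. Engel and Schreieder \cite{ES} gave an exponential lower bound for its degree. Since $h(f)$ is at most the genus of $C$, \ref{thm}.1 also bounds the genus. A bound for the genus does not by itself bound $h(f)$. For instance, if $C$ is hyperelliptic and $A$ is arbitrary, then $h(f)\leq\dim A$ whatever the genus of $C$.

Intersections of $g-1$ theta divisors show that $h_g$ cannot be replaced by a number larger than $1+(g-1)g!/2$. We do not determine the exact growth. The constant $128$ is not optimized, and \ref{thm}.1 beats the obvious bound $h(f)\geq g$ only for $g$ in the thousands. The theorem does not bound arbitrary orbits, and it gives no new bound for the gonality.

\para
In section 2 we reduce the theorem to a lower bound for the dimension of a space of differentials on $C$. They come from holomorphic forms on the universal abelian variety, and are higher versions of the adjoint forms of Collino and Pirola \cite{CP}. This use of Mumford's theorem in families is the method of infinitesimal invariants; see \cite{V2} for a recent application to very general abelian varieties.

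The lower bound is proved in section 3 by degenerating the curve to a graph. Degenerations of curves in abelian varieties over many parameters are used in \cite{EGS} and \cite{ES}. The idea of treating tropical periods as independent variables and forming determinants of vertex positions comes from Kontsevich's approach to the Hodge conjecture, described in \cite{Z}. We let the periods degenerate at widely different speeds. The determinants then become triangular, and a maximum principle produces exponentially many independent ones.

\section{General results}

\para\label{setup}
Let $\cM$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a level 3 structure. Let $S$ be an irreducible variety, \'etale over $\cM$, and let $\cA\to S$ be the induced family. Locally in the classical topology, $S$ has coordinates $\tau_{ab}=\tau_{ba}$ in which the fibres are
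$$
\CC^g/(2\pi i\ZZ^g+\tau\ZZ^g).
$$
We write $\zeta_1,\ldots,\zeta_g$ for the coordinates on $\CC^g$, and $d\tau:=\bigwedge_{a\leq b}d\tau_{ab}$.

A \emph{family of curves} will be a smooth projective curve $\cC\to S$ with connected fibres, together with an $S$-morphism $f:\cC\to\cA$ which is non-constant on every fibre. Let $U\subset S$ be a small open set and $\Omega$ a holomorphic $(N+1)$-form on $\cA_U$. Then
$$
f^*\Omega=\alpha_f(\Omega)\wedge d\tau
$$
for a unique relative holomorphic one-form $\alpha_f(\Omega)$. Writing $\pi$ for the projections to $S$, we define $r(f)$ to be the generic rank of
$$
f^*:\pi_*\Omega^{N+1}_{\cA}\longrightarrow \pi_*\Omega^{N+1}_{\cC}.
$$
The forms $\alpha_f(\Omega)$ span a space of dimension at most $r(f)$ on every fibre, with equality on a general fibre. The number $r(f)$ is unchanged by \'etale base change and by translating $f$ by a section of $\cA$.

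\para\label{mum}
We need two facts from \cite{Mu}, in relative form. Powers of $\cA$ are taken over $S$.

(a) The pairs $(z,z')\in\cA^k\times_S\cA^k$ with $z'\in|z|$ form a countable union of closed subvarieties.

(b) Let $B$ be a smooth $S$-variety, and let $x,y:B\to\cA^k$ be $S$-morphisms with $x(b)\in|y(b)|$ for all $b$. Then every holomorphic form $\Omega$ on $\cA_U$ satisfies
$$
\sum_j x_j^*\Omega=\sum_j y_j^*\Omega\qquad\text{on }B_U.
$$

We recall why Mumford's proof of (b) applies to forms defined only over $U$. Replace $B$ by a suitable smooth variety dominating it. Then there is an $S$-morphism $B\times\PP^1\to{\rm Sym}^{k+m}(\cA/S)$ with values $\sum[x_j]+w$ at $0$ and $\sum[y_j]+w$ at $\infty$. The construction of the trace of $\Omega$ is local and commutes with pull-back. It gives a holomorphic form on $B_U\times\PP^1$. Such a form comes from $B_U$, so its restrictions to $0$ and $\infty$ agree.

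\begin{Proposition}\label{key}
Every family of curves satisfies $r(f)\geq h_g$.
\end{Proposition}

This is proved in section 3. We first derive the theorem from it.

\para\label{third}
{\bf Proof of \ref{thm}.3.}
An isogeny is finite and maps orbits into orbits, so we may assume that the polarization is principal. Put $d:=\max(0,k-h_g)+1$. Let $R_\nu$ be the subvarieties in \ref{mum}(a), for $S=\cM$. Let $W_\nu\subset\cA^k$ be the closed set of those $z$ for which the fibre of $R_\nu$ over $z$ contains $z$ and has dimension at least $d$ there. Then $\dim_z|z|\geq d$ exactly when $z$ lies in some $W_\nu$. It suffices to show that, in a very general fibre, no $W_\nu$ contains a product of $k$ curves.

Suppose the contrary. Curves in the fibres are parametrized by countably many varieties. Hence there are an index $\nu$, a variety $S$ as in \ref{setup}, and families of curves $f_j:\cC_j\to\cA$, such that
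$$
p=(f_1,\ldots,f_k):\ B:=\cC_1\times_S\cdots\times_S\cC_k\longrightarrow\cA^k
$$
has image in $W_\nu$.

For general $b\in B$, regard the tangent line to the $j$-th curve at $b_j$ as a line $T_j$ in the Lie algebra of the fibre of $\cA$. Put
$$
H_b:=\Big\{(u_j)\in T_1\oplus\cdots\oplus T_k:\ \sum_j\alpha_{f_j}(\Omega)(u_j)=0\ \text{ for all }\Omega\Big\}.
$$
Fix $j$ and let $b_j$ move in its curve. By \ref{key}, the functionals $\Omega\mapsto\alpha_{f_j}(\Omega)(u_j)$ span a space of dimension at least $h_g$. Choosing $b_1,b_2,\ldots$ in turn, we can therefore make the first $\min(k,h_g)$ of them independent. So, after shrinking $B$, the spaces $H_b$ form a vector bundle $H$ of rank less than $d$.

The pull-back of $R_\nu$ to $B\times_S\cA^k$ has an irreducible component $R$ which contains the graph of $p$ and has dimension at least $\dim B+d$. The normal cone of this graph in $R$ has general fibre of dimension at least $d$ over $B$. That fibre is not contained in $H_b$.

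Take a resolution of $R$ on which the ideal of the graph defines a normal crossing divisor. This divisor maps onto the projectivized normal cone. So one of its components dominates $B$ and does not map into $\PP(H)$. At a general point of that component, choose a local section over $B$ and a transverse coordinate $\epsilon$. We obtain holomorphic maps
$$
x_j(b,\epsilon)=p_j(b)+\epsilon^m u_j(b)+O(\epsilon^{m+1}),\qquad m\geq1,\quad u(b)\notin H_b .
$$
By \ref{mum}(b), applied on the resolution, $\sum x_j^*\Omega=\sum p_j^*\Omega$ for all holomorphic forms $\Omega$ on $\cA_U$. Contract with $\partial/\partial\epsilon$, divide by $m\epsilon^{m-1}$ and put $\epsilon=0$. This gives
\begin{equation}\label{contr}
\sum_j p_j^*(\iota_{u_j}\Omega)=0 .
\end{equation}

First take $\Omega=d\zeta_a\wedge d\zeta_c\wedge d\tau$, and let $w_j$ be a local fibre coordinate on $\cC_j$. The $j$-th term of (\ref{contr}) is $(u_j\wedge\partial f_j/\partial w_j)_{ac}\,dw_j\wedge d\tau$. The forms $dw_j\wedge d\tau$ are independent, so $u_j\in T_j$ for all $j$.

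Next take any $\Omega$ of degree $N+1$. Since $u_j\in T_j$, (\ref{contr}) now reads $\sum\alpha_{f_j}(\Omega)(u_j)\,d\tau=0$. Hence $u(b)\in H_b$, a contradiction.
\qed

\para\label{first}
{\bf Proof of \ref{thm}.1 and \ref{thm}.2.}
Let $k=h(f)+1$. Every component of every fibre of the Abel--Jacobi map $C^k\to J(C)/P_f$ has positive dimension. The finite map $f^k$ sends each fibre into an orbit. By \ref{thm}.3 we get $k>h_g$, which is \ref{thm}.1.

Now let $Z\subset C^k$ be as in \ref{thm}.2, of dimension $d$. The differences of points of $Z$ generate an abelian subvariety of $J(C)$ killed by $f_*$. So $Z$ lies in a fibre of $C^k\to J(C)/P_f$. Some projection $Z\to C^d$ is dominant, and the tangent lines to the image of $C$ span the Lie algebra of $J(C)/P_f$. At a general point of $Z$, the differential of $C^k\to J(C)/P_f$ therefore has rank at least $\min(d,h(f))$. Hence $k-d\geq\min(d,h_g)$.
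\qed

\section{Proof of \ref{key}}

\para\label{order}
Let $L$ be the $\QQ$-vector space with basis $Q_{ab}=Q_{ba}$, $1\leq a\leq b\leq g$. Order it lexicographically, with
$$
Q_{11}\gg Q_{22}\gg Q_{12}\gg Q_{33}\gg Q_{23}\gg Q_{13}\gg Q_{44}\gg\cdots\gg Q_{1g}>0 .
$$
Let $L_l$ be the span of the $Q_{ab}$ with $\max(a,b)\geq l$. These subspaces are convex: if $0\leq\ell\leq\ell'$ and $\ell'\in L_l$, then $\ell\in L_l$. For $\ell=\sum_{a\leq b}\ell^{ab}Q_{ab}$ we write
$$
q^\ell:=\exp\Big(\sum\ell^{ab}\tau_{ab}\Big),\qquad d\ell:=\sum\ell^{ab}d\tau_{ab}.
$$

After a base change and a translation, $\cC$ has a section $o$ with $f(o)=0$. We apply Lemma \ref{chart} of the appendix and work over the polydisc $\Delta$ given there. Its coordinates are $t_\nu=q^{\ell_\nu}$, where $\ell_1,\ldots,\ell_N$ is a basis of $L$ consisting of positive elements.

Let $\Gamma$ be the dual graph of the stable curve over $t=0$. The curves are smooth where $t_1\cdots t_N\neq0$. So the node corresponding to an edge $e$ has a local equation
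$$
xy=q^{\ell_e},\qquad \ell_e\in L,\quad \ell_e>0 .
$$

\begin{Proposition}\label{graph}
There are vectors $v_e\in\ZZ^g$, attached to the oriented edges and changing sign with the orientation, and a non-zero homomorphism $\lambda:H_1(\Gamma,\ZZ)\to\ZZ^g$, with the following properties. Let $\tG\to\Gamma$ be the connected covering with group ${\rm Im}\,\lambda$.
\begin{enumerate}
\item At each vertex, the $v_e$ of the outgoing edges have sum zero.
\item There is a map $\phi$ from the vertices of $\tG$ to $L^g$, vanishing at one vertex, such that
$$
\phi(p')-\phi(p)=\ell_ev_e,\qquad \phi(p+\mu)=\phi(p)+Q\mu
$$
for each edge $e$ from $p$ to $p'$ and each $\mu\in{\rm Im}\,\lambda$.
\item Let $e$ start at $p$, and let $x$ be the coordinate of this node on the component $p$. On a small annulus around $x=0$, a branch of $\zeta\circ f$ is
$$
\log q^{\phi(p)}+v_e\log x+\eta(x,t).
$$
Here $\eta$ is holomorphic near $t=0$, and $\eta(x,0)$ extends holomorphically to $x=0$.
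\end{enumerate}
\end{Proposition}

\noindent{\bf Proof.}
The vector $\omega=f^*d\zeta$ of relative one-forms has its periods in $2\pi i\ZZ^g+\tau\ZZ^g$. Cover the punctured polydisc by finitely many sectors and apply Riemann's bilinear relations on each. The $L^2$-norm of $\omega$ is then seen to be bounded by a polynomial in the $|\log|t_\nu||$. Hence $\omega$ extends holomorphically across the smooth points of the singular fibres. The total space is normal and the nodes have codimension two, so $\omega$ extends to a section of the relative dualizing sheaf.

At a node we can thus write
$$
\omega=\Big(v(t)+\sum_{n>0}a_n(t)x^n+\sum_{n>0}b_n(t)y^n\Big)\frac{dx}{x}.
$$
The period $2\pi i\,v(t)$ is holomorphic at $t=0$, so it is a constant $2\pi i\,v_e$ with $v_e\in\ZZ^g$. The residue theorem gives 1.

Now continue $\zeta=\int_o\omega$ along a path. On the component containing $o$ it is locally holomorphic across $t=0$. Suppose that on the component $p$ it equals $\log q^{\phi(p)}$ plus such a function. Integrating the series above gives 3. Substituting $\log x=\log q^{\ell_e}-\log y$ gives the same description on the next component, with $\phi(p')=\phi(p)+\ell_ev_e$.

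A loop in a smooth fibre changes $\zeta$ by some $2\pi i\mu'+\tau\mu$, so it changes $\phi$ by $Q\mu$. Thus $\mu$ depends only on the image of the loop in $H_1(\Gamma,\ZZ)$. This defines $\lambda$ and proves 2. If $\lambda$ were zero, the functions $\exp\zeta_a$ would be holomorphic on a compact fibre, and $f$ would be constant there.
\qed

\para\label{levels}
For each $a$, the numbers $v_{e,a}$ form a cycle $v^a$ on $\Gamma$. By \ref{graph}.2,
\begin{equation}\label{energy}
\sum_{e\in\Gamma}\ell_ev_{e,a}v_{e,b}=\big(Q\lambda(v^a)\big)_b .
\end{equation}
The left side is symmetric in $a$ and $b$. Comparing coefficients of the $Q_{cd}$ on the right shows that $\lambda(v^a)$ is $c$ times the $a$-th unit vector, with $c$ independent of $a$. So $\sum\ell_ev_{e,a}^2=cQ_{aa}$, and all terms on the left are non-negative.

The \emph{level} of an edge $e$ is the largest $l$ with $\ell_e\in L_l$. By convexity,
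\begin{equation}\label{tri}
v_{e,a}\neq0\quad\Longrightarrow\quad e\text{ has level at least }a .
\end{equation}
In particular $\phi_l(p)\in L_l$ for every vertex $p$. For $i\leq l$, let $y_{li}(p)$ be the coefficient of $Q_{il}$ in $\phi_l(p)$, and put
$$
Y_l:=(y_{ll},y_{l,l-1},\ldots,y_{l1}).
$$
This is the class of $\phi_l$ in $L_l/L_{l+1}$, and we order its values lexicographically. By (\ref{tri}), \emph{$Y_l$ can change only along edges of level $l$.}

Let $0\leq j<g$. A \emph{$j$-cluster} is a connected component of the graph obtained from $\tG$ by deleting the edges of level at most $j$. The functions $Y_1,\ldots,Y_j$ are constant on it. A cluster is \emph{heavy} if it contains an edge with $v_{e,g}\neq0$. A vertex is \emph{$j$-heavy} if its $j$-cluster is heavy. Edges with $v_{e,g}\neq0$ have level $g$, so a heavy $j$-cluster contains $l$-heavy vertices for all $j\leq l<g$.

\begin{Lemma}\label{heavy}
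Let $K$ be a $j$-cluster. If $K$ is not heavy, then $v_{e,a}=0$ for all edges $e$ of $K$ and all $a>j$. If $K$ is heavy, then $y_{aa}$ is non-constant on $K$ for every $a>j$. The $0$-cluster $\tG$ is heavy.
\end{Lemma}

\noindent{\bf Proof.}
Let $\bar K$ be the image of $K$ in $\Gamma$. For a cycle $\gamma$ in $\bar K$, the translation $\lambda(\gamma)$ preserves $K$. Moreover $Q\lambda(\gamma)\in L_{j+1}^g$, so $\lambda(\gamma)_a=0$ for $a\leq j$.

For $a>j$, the restriction $v^a_K$ of $v^a$ to $\bar K$ is a cycle, by (\ref{tri}). Apply the argument following (\ref{energy}) to these cycles and to the indices greater than $j$. It shows that $\lambda(v^a_K)$ is $c_K$ times the $a$-th unit vector, where
$$
\sum_{e\in\bar K}\ell_ev_{e,a}^2=c_KQ_{aa}\qquad\text{for all }a>j .
$$
Taking $a=g$, we see that $c_K\neq0$ exactly when $K$ is heavy. The first assertion follows. So does the second, since $\lambda(v^a_K)$ adds $c_K$ to $y_{aa}$. Finally $\lambda\neq0$, so some $v_e$ is non-zero and $\tG$ is heavy.
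\qed

\begin{Proposition}\label{max}
Let $1\leq l<g$ and let $K$ be a heavy $(l-1)$-cluster.
\begin{enumerate}
\item For each vertex $p$ of $K$ there are $l$-heavy vertices $p^-,p^+$ of $K$ with
$$
Y_l(p^-)\leq Y_l(p)\leq Y_l(p^+),\qquad Y_m(p^\pm)=Y_m(p)\quad(m\neq l).
$$
\item There are two $l$-heavy vertices of $K$ with different values of $y_{ll}$ and the same $Y_m$ for all $m\neq l$.
\end{enumerate}
\end{Proposition}

\noindent{\bf Proof.}
Consider the paths in $K$ starting at $p$ along which $Y_l$ does not decrease and no vertex, except possibly the last, is $l$-heavy. Let $R$ be the set of their end points. By (\ref{tri}) and \ref{heavy}, each $Y_m$ with $m\neq l$ is constant on $R$. Different lifts of a vertex of $\Gamma$ have different $Y_g$. Since $l<g$, the set $R$ is finite.

Suppose that $R$ contains no $l$-heavy vertex. Let $R'\subset R$ be the set where $Y_l$ is maximal. Along an edge of $K$ leaving $R'$ the function $Y_l$ decreases strictly, so $v_{e,l}<0$. All other edges leaving $R'$ have level less than $l$, so $v_{e,l}=0$. Summing \ref{graph}.1 over $R'$, we find that no edge of $K$ leaves $R'$. Then $R'$ contains all vertices of $K$, some of which are $l$-heavy. This contradiction gives $p^+$, and $p^-$ is found in the same way.

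By \ref{heavy}, some edge of $K$ has end points with $y_{ll}(p_0)<y_{ll}(p_1)$. This edge has level $l$, so the other $Y_m$ agree at $p_0$ and $p_1$. The vertices $p_0^-$ and $p_1^+$ prove 2.
\qed

\para\label{adm}
We call a function on the vertices of $\tG$ an \emph{admissible product} if it has the form
\begin{equation}\label{prod}
\prod_{a=1}^s\,(y_{l_ai_a}-y_{m_ai_a}),\qquad i_a\leq l_a<m_a,\quad s\geq0,
\end{equation}
where the $2s$ numbers $l_a,m_a$ are distinct and $i_a\notin\{l_b,m_b\}$ for $a\neq b$. Let $\cF_j$ be the complex span of the admissible products whose indices are all greater than $j$. For a $j$-cluster $K$, let $\rho_j(K)$ be the dimension of the restriction of $\cF_j$ to $K$.

\begin{Proposition}\label{upper}
We have $\rho_0(\tG)\leq 1+N\,r(f)$.
\end{Proposition}

\noindent{\bf Proof.}
View $\psi\in(L\otimes\CC)^g$ as a $g\times N$ matrix, whose entry $\psi_r^{ab}$ is the coefficient of $Q_{ab}$ in $\psi_r$. To the product (\ref{prod}) we attach the combination of minors
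$$
F(\psi):=\sum_{r_1,\ldots,r_s}(-1)^{\#\{a:\,r_a=m_a\}}\,
\det\big(\psi_{r_a}^{i_br_b}\big)_{1\leq a,b\leq s},\qquad r_a\in\{l_a,m_a\}.
$$
For $\psi=\phi(p)$ the entries with $r_b<r_a$ vanish. Each determinant is then the product of its diagonal entries, so $F(\phi(p))$ is the value of (\ref{prod}) at $p$.

Next, $F(\psi+Q\mu)=F(\psi)$ for all $\psi$ and $\mu\in\ZZ^g$. Indeed, by admissibility, adding $Q\mu$ adds the diagonal matrix $(\mu_{i_a})$ to each of the matrices above. Expand the determinants in these diagonal entries. A term which uses the $a$-th one does not depend on $r_a$, so it cancels in the signed sum.

The minors of $\psi$ are the Pl\"ucker coordinates of the subspace $\{d\zeta_r=d\psi_r\}$. So there is a unique $N$-form $\Psi_F$, with constant coefficients in the $d\zeta_r$ and $d\tau_{ab}$, whose restriction to each such subspace is $F(\psi)\,d\tau$. By uniqueness it is invariant under $\zeta\mapsto\zeta+\tau\mu$, hence it is a holomorphic form on $\cA$. We extend this construction linearly to the span $\mathcal P$ of the polynomials $F$.

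Let $\ell\in L$ and $w\in\CC^g$. Substituting $d\zeta=w\,dx/x+d\psi$ turns $\Psi_F$ into $F(\psi)\,d\tau+(dx/x)\wedge\beta$, where $\beta$ is linear in $w$. Replacing $dx/x$ by $d\ell$ gives $d\ell\wedge\beta=(F(\psi+\ell w)-F(\psi))\,d\tau$. So $d\ell\wedge\Psi_F$ turns into
\begin{equation}\label{res}
\big(F(\psi)-F(\psi+\ell w)\big)\,\frac{dx}{x}\wedge d\tau ,
\end{equation}
and the coefficient is linear in $w$.

On the annulus of \ref{graph}.3, the map $f$ gives such a substitution, with $w=v_e+x\,\partial\eta/\partial x$ and $\psi=\phi(p)+O(|t|)$. The last estimate holds because $\partial/\partial\tau_{ab}$ is a combination of the $t_\nu\,\partial/\partial t_\nu$. For $\Omega$ in the span of the forms $d\ell\wedge\Psi_F$, we can therefore define
$$
\Pi(\Omega)_e:=\lim_{t\to0}\ \frac1{2\pi i}\oint\alpha_f(\Omega),
$$
the integral being taken around this annulus. By (\ref{res}),
\begin{equation}\label{diff}
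\Pi(d\ell_e\wedge\Psi_F)_e=F(\phi(p))-F(\phi(p'))
\end{equation}
for an edge $e$ from $p$ to $p'$.

The map $\Pi$ is a limit of linear maps of rank at most $r(f)$, so it has rank at most $r(f)$. The conditions $\Pi(d\tau_{ab}\wedge\Psi_F)=0$, for all $a\leq b$, thus define a subspace of codimension at most $Nr(f)$ in $\mathcal P$. By (\ref{diff}), $F\circ\phi$ is constant for every $F$ in this subspace.
\qed

\para\label{trees}
It remains to bound $\rho_0(\tG)$ from below. Proposition \ref{max} produces vertices which differ at one level. The functions (\ref{prod}) see such a difference only by comparison with a later level, and later steps may alter that level. We show that either few levels are altered, or the alterations themselves produce many more vertices.

Fix a heavy $j$-cluster $K$, and let $j\leq n<g$. A \emph{tree of depth $0$ ending at $n$} is a single $n$-heavy vertex of $K$. A \emph{tree of depth $d$ ending at $n$} is a union $T=T^-\cup T^+$ of two such trees of depth $d-1$, together with a label $(l,i)$, such that:
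\begin{itemize}
\item $j<i\leq l\leq n$, and $l$ is smaller than the first entry of every label in $T^\pm$;
\item $y_{li}$ is constant on $T^-$ and on $T^+$, with different values;
\item $Y_m$ is constant on $T$ for every $m>n$.
\end{itemize}
We call each splitting in this recursion a \emph{fork}. The tree has $2^d$ vertices, and each lies below $d$ forks, with distinct values of $l$.

Given two vertices $p$ and $p'$, we call $m$ an \emph{error} of $p'$ with respect to $p$ if $y_{mi}(p')\neq y_{mi}(p)$ for some $i$ with $j<i\leq m$.

\begin{Lemma}\label{dich}
Let $j\leq n\leq n'<g$, let $E\geq0$, and let $p$ be an $n$-heavy vertex of $K$. Consider the $n'$-heavy vertices of $K$ which have the same $Y_m$ as $p$ for all $m\notin(n,n']$. Among them there is
\begin{itemize}
\item either a tree of depth $E$ ending at $n'$, all of whose labels have $l>n$,
\item or a vertex with fewer than $E$ errors with respect to $p$.
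\end{itemize}
\end{Lemma}

\noindent{\bf Proof.}
We use induction on $n'-n$. If $n=n'$, the vertex $p$ gives the first alternative for $E=0$ and the second for $E>0$. Otherwise put $l=n+1$ and take $p^\pm$ from \ref{max}.1. If $E=0$, apply the induction hypothesis to $p^+$. Assume now that $E>0$.

Suppose that $y_{li}(p^-)=y_{li}(p^+)$ for all $i>j$. These are the leading coordinates of $Y_l$, so they also agree with those of $p$. Again apply the induction hypothesis to $p^+$, with the same $E$.

Suppose instead that $y_{li}(p^-)\neq y_{li}(p^+)$ for some $i>j$. Apply the induction hypothesis to both vertices, with $E-1$. If both give trees, their union is a tree of depth $E$ with label $(l,i)$. If not, we get a vertex with fewer than $E-1$ errors with respect to $p^-$ or $p^+$. It has fewer than $E$ errors with respect to $p$.
\qed

\begin{Lemma}\label{select}
Let $T$ be a tree of depth $d\geq1$ ending at $n$. Assume that $n-j\leq8d$ and $n':=n+8d\leq g$, and let $0\leq E\leq 2d$. For each $p\in T$ let $p'$ be a vertex with $Y_m(p')=Y_m(p)$ for $m\leq n$, and with at most $E$ errors with respect to $p$. Then there are a subset $T'\subset T$ with
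$$
\#T'\geq\Big(2-\frac{2E}{7d}\Big)^{d/4}
$$
and, for each $p\in T'$, a combination $\Phi_p$ of admissible products with indices in $(j,n']$, such that
$$
\Phi_p(p')\neq0,\qquad \Phi_p(u')=0\quad\text{for }u\in T',\ u\neq p .
$$
\end{Lemma}

\noindent{\bf Proof.}
Choose independently and uniformly at random a subset $R\subset(j,n]$, an injection $\sigma:(j,n]\to(n,n']$, and one side of each fork. Call a fork with label $(l,i)$ \emph{open} if $l\in R$ and $i\notin R\setminus\{l\}$. Each fork is open with probability at least $1/4$.

Let $T'$ consist of the $p\in T$ with the following two properties. At each fork above $p$ which is not open, $p$ lies on the chosen side. At each open fork above $p$, with label $(l,i)$, the number $\sigma(l)$ is not an error of $p'$.

Fix $R$, and let $s\leq d$ be the number of open forks above $p$. When the $s$ relevant values of $\sigma$ are chosen in turn, at least $7d$ values are available at each step, and at most $E$ of them are errors. So $p\in T'$ with conditional probability at least
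$$
2^{-(d-s)}\Big(1-\frac{E}{7d}\Big)^s=2^{-d}\Big(2-\frac{2E}{7d}\Big)^s .
$$
The mean of $s$ is at least $d/4$, and $2-2E/7d>1$. By Jensen's inequality, the mean of $\#T'$ is at least $(2-2E/7d)^{d/4}$. Fix a choice for which $T'$ is this large.

For $p\in T'$ put
$$
\Phi_p:=\prod\,(y_{li}-y_{\sigma(l)i}-c).
$$
The product runs over the open forks above $p$, with labels $(l,i)$. The constant $c$ is the value of $y_{li}-y_{\sigma(l)i}$ on the side of that fork which does not contain $p$. By the definition of an open fork, $\Phi_p$ expands into admissible products.

Each factor has the same value at $p'$ as at $p$, and this value is non-zero. Now let $u\in T'$ be different from $p$. The fork which separates $u$ from $p$ is open, because both lie in $T'$. The corresponding factor has the same value at $u'$ as at $u$, namely zero.
\qed

\begin{Proposition}\label{lower}
Every heavy $j$-cluster $K$ satisfies
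$$
\rho_j(K)\geq 2^{(g-j-9)/128}.
$$
\end{Proposition}

\noindent{\bf Proof.}
We use descending induction on $j$. If $g-j\leq9$, the constant functions suffice. Otherwise put $n_d:=j+8d-7$, so that
$$
n_1=j+1,\qquad n_2<g,\qquad n_{2d}=n_d+8d .
$$
By \ref{max}.2 there is a tree of depth $1$ ending at $n_1$. Let $d$ be the largest power of two such that $n_{2d}<g$ and $K$ contains a tree $T$ of depth $d$ ending at $n_d$. Put $n'=n_{2d}$.

Suppose first that $n_{4d}\geq g$, so that $g-j\leq32d$. Apply \ref{select} with $p'=p$ and $E=0$. This gives
$$
\rho_j(K)\geq2^{d/4}\geq2^{(g-j)/128}.
$$

Suppose now that $n_{4d}<g$. By the choice of $d$, there is no tree of depth $2d$ ending at $n'$. So \ref{dich} gives, for each $p\in T$, an $n'$-heavy vertex $p'$ of $K$ with the same $Y_m$ for $m\leq n_d$ and with fewer than $2d$ errors. Apply \ref{select} with $E=2d$. Since $(10/7)^2>2$, we obtain
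$$
\#T'\geq(10/7)^{d/4}\geq2^{d/8}.
$$
Let $K_p\subset K$ be the $n'$-cluster of $p'$; it is heavy. The function $\Phi_p$ is constant on every $n'$-cluster. So it is non-zero on $K_p$ and zero on $K_u$ for all other $u\in T'$. Moreover $\Phi_p\,\cF_{n'}\subset\cF_j$, because the two factors have disjoint sets of indices. By induction,
$$
\rho_j(K)\geq\sum_{p\in T'}\rho_{n'}(K_p)\geq 2^{d/8}\cdot2^{(g-n'-9)/128}.
$$
As $n'\leq j+16d$, the right side is at least $2^{(g-j-9)/128}$.
\qed

\para
By \ref{heavy}, we may apply \ref{lower} to $K=\tG$ and $j=0$. Together with \ref{upper} this gives
$$
2^{(g-9)/128}\leq1+N\,r(f).
$$
Hence $r(f)\geq h_g$. This proves \ref{key}, and with it Theorem \ref{thm}.
\qed

\section{Appendix}

\para
We construct the degeneration used in section 3. It is a form of the Newton--Puiseux theorem in several variables. We use three standard results.

(a) A henselian valued field with residue field $\CC$ and divisible value group is algebraically closed. (In residue characteristic zero, the degree of a finite extension is the product of the ramification index and the residue degree; see \cite{EP}.)

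(b) A holomorphic map from a product of punctured discs to $\cM$ extends to a holomorphic map from the polydisc to the Satake compactification \cite{Bo}.

(c) The moduli stack of stable pointed curves is proper \cite{Kn}.

\begin{Lemma}\label{chart}
Let $f:\cC\to\cA$ be a family of curves over $S$, with a section $o$. There are a basis $\ell_1,\ldots,\ell_N$ of $L$ consisting of positive elements, a polydisc $\Delta$ with coordinates $t_\nu=q^{\ell_\nu}$, and a local isomorphism
$$
\Delta^*:=\{t\in\Delta:\ t_1\cdots t_N\neq0\}\longrightarrow S,
$$
with the following properties. The pull-back of $\cA$ has fibres $\CC^g/(2\pi i\ZZ^g+\tau\ZZ^g)$, where $\tau_{ab}=\log q^{Q_{ab}}$. The pull-back of $(\cC,o)$ extends to a stable pointed curve over $\Delta$.
\end{Lemma}

\noindent{\bf Proof.}
Call a basis of positive elements a \emph{chart}. Every finite set of positive elements of $L$ lies in the $\NN$-span of a chart. To see this, list the $Q_{ab}$ in decreasing order as $E_1,\ldots,E_N$, put $E_{N+1}=0$, and take
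$$
\ell_\nu=(E_\nu-ME_{\nu+1})/M',
$$
with $M$ a large integer and $M'$ sufficiently divisible. So the rings of convergent series $\CC\{q^{\ell_1},\ldots,q^{\ell_N}\}$ form a directed system. Let $\cO$ be their union.

A non-zero series has finitely many exponents which are minimal for divisibility. Choose a finer chart whose $\NN$-span contains the differences between these exponents and the smallest of them in the order of $L$. In that chart the series is a monomial times a unit. Hence $\cO$ is a valuation ring with value group $L$ and residue field $\CC$. It is henselian, being a direct limit of henselian local rings. By (a), its fraction field $\mathcal K$ is algebraically closed.

Take a chart whose $\NN$-span contains all $Q_{ab}/3$ and the positive elements $Q_{aa}-\sum_{b\neq a}Q_{ab}$. On the punctured unit polydisc, the matrix $-{\rm Re}\,\tau$ is then strictly diagonally dominant with positive entries, so it is positive definite. We obtain a family of principally polarized abelian varieties with level 3 structure, and a local isomorphism $\Delta^*\to\cM$.

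By (b), this map induces an embedding $\CC(\cM)\to\mathcal K$. The embedding extends to $\CC(S)$, because $\mathcal K$ is algebraically closed. In a suitable chart, the images of finitely many non-zero generators of the coordinate ring of an affine open subset of $S$ are Laurent monomials times units. After shrinking $\Delta$, they define a lift $\Delta^*\to S$.

By (c), the pointed curve over $\mathcal K$ has a stable model over $\cO$. For a sufficiently fine chart, this model is defined over $\CC\{t\}$, and its identification with $(\cC,o)$ is defined over $\CC\{t\}[1/t_1\cdots t_N]$. Shrinking $\Delta$ once more completes the proof.
\qed

\begin{thebibliography}{EGS}

\bibitem[AP]{AP} A. Alzati and G. P. Pirola, Rational orbits on three-symmetric products of abelian varieties, Trans. Amer. Math. Soc. 337 (1993).

\bibitem[Bo]{Bo} A. Borel, Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem, J. Differential Geom. 6 (1972).

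\bibitem[CP]{CP} A. Collino and G. P. Pirola, The Griffiths infinitesimal invariant for a curve in its Jacobian, Duke Math. J. 78 (1995).

\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman and S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.

\bibitem[ES]{ES} P. Engel and S. Schreieder, On the degree of subvarieties on abelian varieties, arXiv:2606.31894.

\bibitem[EP]{EP} A. J. Engler and A. Prestel, Valued Fields, Springer, 2005.

\bibitem[Kn]{Kn} F. Knudsen, The projectivity of the moduli space of stable curves II, Math. Scand. 52 (1983).

\bibitem[Ma]{Ma} O. Martin, On a conjecture of Voisin on the gonality of very general abelian varieties, Adv. Math. 369 (2020).

\bibitem[Mu]{Mu} D. Mumford, Rational equivalence of 0-cycles on surfaces, J. Math. Kyoto Univ. 9 (1969).

\bibitem[P1]{P1} G. P. Pirola, Curves on generic Kummer varieties, Duke Math. J. 59 (1989).

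\bibitem[P2]{P2} G. P. Pirola, Abel--Jacobi invariant and curves on generic abelian varieties, in: Abelian Varieties (Egloffstein, 1993), de Gruyter, 1995.

\bibitem[V1]{V1} C. Voisin, Chow rings and gonality of general abelian varieties, Ann. H. Lebesgue 1 (2018).

\bibitem[V2]{V2} C. Voisin, On the Chow ring of very general abelian varieties and a question of Pirola, arXiv:2607.07053.

\bibitem[Z]{Z} I. Zharkov, Tropical abelian varieties, Weil classes and the Hodge conjecture, arXiv:2002.02347.

\end{thebibliography}

\end{document}
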